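\documentclass[review]{elsarticle}

\journal{Journal}

\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newenvironment{proof}{\par \vspace{0.3cm} \noindent{\sc Proof:} \ignorespaces}%
{\nolinebreak\hfill $\square$\par \medskip}
\newcommand{\step}[1]{\par\vspace{0.3cm}\noindent\underline{\bf #1}\par\nopagebreak\vspace{0.2cm}}

\begin{document}

\begin{frontmatter}

\title{On the onset of chaos in the Lorenz equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Numerical studies of the Lorenz equations with $\sigma=10$ and $b=8/3$ place the first appearance of chaotic dynamics at the homoclinic bifurcation $r_h\approx 13.926$. So far, chaos has been ruled out only for $r\le 12$.

We prove that $r_h$ is the exact threshold. For $r\le r_h$ every solution converges to an equilibrium or to a periodic orbit on which $X$ has one maximum and no zero, so the topological entropy vanishes. For all $r$ slightly above $r_h$ the entropy is positive. Whenever $\sigma>\max(1,2b-1)$, we also show that the homoclinic value is the exact threshold for solutions with infinitely many sign changes of $X$. We do not decide whether periodic orbits actually occur for $12<r\le r_h$, but for $r<r_h$ we reduce this question to a single trajectory.
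\end{abstract}

\end{frontmatter}

\section{Introduction}

A basic task for a family of differential equations is to find the parameter at which its dynamics cease to be simple. We study this question for the Lorenz equations \cite{lorenz}
\begin{equation}\label{lorenz}
\dot X=\sigma(Y-X),\qquad \dot Y=rX-Y-XZ,\qquad \dot Z=XY-bZ,
\end{equation}
where $\sigma,b>0$ are fixed and $r>0$ varies. All solutions approach a compact global attractor, and by the entropy of \eqref{lorenz} we mean the topological entropy of the flow on it.

For the classical values $\sigma=10$, $b=8/3$, the accepted picture is due to Afraimovich, Bykov and Shilnikov \cite{abs} and to Kaplan and Yorke \cite{ky}, see also \cite{sparrow}. At $r_h\approx13.926$ the unstable manifold of the origin forms two homoclinic loops, whose splitting creates the first chaotic invariant set. Bifurcation theory describes a neighborhood of the loops. It does not exclude that a chaotic set has appeared earlier, somewhere else in the phase space.

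Homoclinic orbits have been studied by comparison and shooting methods in \cite{belykh,leonov,ht,chen}. By results of Leonov \cite{leonov} and Chen \cite{chen}, the origin has a homoclinic orbit for some $r>1$ if and only if $3\sigma>2b+1$. Hassard and Zhang \cite{hz} located the loops for the classical values in $13.9265<r<13.927$, using interval arithmetic. Computer-assisted proofs of chaos are available at $r=28$ \cite{gz,tucker} and, recently, at $r=18$ \cite{msw}.

The absence of chaos has been shown with Lyapunov functions and dimension estimates. Every solution converges to an equilibrium if $r<(\sigma+b)(b+1)/\sigma$, see \cite{lkkk,kmkk}; for the classical values this bound is about $4.64$. The closest earlier work is that of Parker \cite{parker}, who extended convergence to $r\le12$ with polynomial Lyapunov functions, found by sum-of-squares optimization and validated by interval arithmetic. He reports that higher degrees give no significant improvement.

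In this paper we show that the entropy is zero for all $r\le r_h$ and positive immediately afterwards, see Theorem \ref{main}. The difficulty is that $r_h$ is not given by a formula, so the argument may lose nothing near the loops. We therefore use the homoclinic orbit itself as a barrier, in variables in which it can be compared with other solutions. This confines the long-time dynamics to the half-spaces $\pm X>0$. There we study the first variation equation modulo the direction of the flow, as in Borg's criterion for orbital stability \cite{borg}, and find an invariant family of cones. The theorem of \cite{hz} is the only computer-assisted result that we use. On $12<r\le r_h$ our conclusion is weaker than Parker's is on $r\le12$, since we do not exclude periodic orbits of the simplest type.

The paper is organized as follows. Section \ref{conf} proves the confinement for all $\sigma>\max(1,2b-1)$, and Section \ref{sharp} shows that it fails immediately above $r_h$. Section \ref{conv} determines the limit sets for the classical values, and Section \ref{con} contains the conclusions.

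\section{Confinement}
\label{conf}

Unless stated otherwise, we assume that $r>1$ and
\begin{equation}\label{hyp}
\sigma>\max(1,2b-1).
\end{equation}
We write
$$\lambda=\sigma+1,\qquad \beta=2\sigma-b,\qquad \mu=\beta-\lambda/2,\qquad c=\sigma(r-1),$$
so that $\lambda>2b$ and $0<\mu<\beta$. Let $\gamma>0$ solve $\gamma^2+\lambda\gamma=c$. With $h=X^2/2$ and $u=\sigma Z-h$, the equations take the well-known form (see \cite{belykh}, and \cite{bbs} for its history)
\begin{equation}\label{duff}
\ddot X+\lambda\dot X=(c-h-u)X,\qquad \dot u=\beta h-bu.
\end{equation}
The system is symmetric under $(X,\dot X)\mapsto(-X,-\dot X)$. The \emph{axis} $X=\dot X=0$ is invariant, and off the axis all zeros of $X$ are simple. The equilibria are the origin $O$, with eigenvalues $\gamma$, $-b$ and $-\gamma-\lambda$, and two points $C^\pm$ with $\pm X>0$ and
$$h=h_*:=\frac{bc}{2\sigma},\qquad u=u_*:=\frac{\beta c}{2\sigma}.$$
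Let $\Gamma_r$ be the branch of the unstable manifold of $O$ which starts in $X>0$. We call it a \emph{principal homoclinic orbit} if it stays in $X>0$ and converges to $O$.

\begin{theorem}\label{th:conf}
Assume \eqref{hyp}. Then there is $r_h\in(1,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] $\Gamma_r$ is a principal homoclinic orbit if and only if $r=r_h$. For $1<r<r_h$ it stays in $X>0$ and does not converge to $O$.
\item[(ii)] If $1<r\le r_h$, then along every solution off the axis $X$ has only finitely many zeros in $t\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Step 1 introduces the variables and Step 2 describes $\Gamma_r$ in them. Step 3 contains the comparison argument, which is applied in Step 4 to a set of initial conditions. We deduce (i) in Step 5 and (ii) in Step 6.

\step{Step 1: Variables}

The function
$$W=\tfrac12(\dot X^2+\lambda X\dot X)+h\left(\tfrac12h+u-c\right)$$
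is positive at every simple zero of $X$, and \eqref{duff} gives
\begin{equation}\label{W}
\dot W=-\lambda W+h(\mu h-bu).
\end{equation}
(For $b=0$, $\sigma=1/3$, the function $e^{\lambda t}W$ is a known integral \cite{tw}.) Where $X\ne0$, put
$$R=\dot X/X,\qquad F=c-R^2-\lambda R=(\gamma-R)(R+\gamma+\lambda).$$
Then
\begin{equation}\label{R}
\dot h=2Rh,\qquad \dot R=F-h-u=-\frac h2-\frac Wh,\qquad hF=uh+\frac{h^2}2-W.
\end{equation}

Off the axis $e^{bt}u$ is strictly increasing, so the region $u>0$ is positively invariant. There we put $\eta=h/u$ and $\Omega=W/u^2$. With
$$k=\lambda-2b+2\beta\eta=\lambda+2\frac{\dot u}u>0,\qquad \phi(\eta)=\frac{\eta(\mu\eta-b)}{\lambda-2b+2\beta\eta},$$
equation \eqref{W} becomes
\begin{equation}\label{Om}
\dot\Omega=-k\,(\Omega-\phi(\eta)).
\end{equation}
The function $\phi$ is negative on $(0,b/\mu)$, and $\phi'>0$ on $[b/\mu,\infty)$. Hence $\phi_+=\max(\phi,0)$ is nondecreasing. Moreover $\phi_+(\eta)\le\eta/2$.

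Where $u>0$ and $X\neq0$, let $D=\beta\eta-b-2R$. Then
\begin{equation}\label{D}
\dot\eta=-\eta D,\qquad \dot D=-\beta\eta D-2\dot R.
\end{equation}
By \eqref{R}, $F>0$ is equivalent to $\Omega<\eta+\eta^2/2$, and in this case
\begin{equation}\label{g}
\dot R=-F\,g(\eta,\Omega),\qquad g(\eta,\Omega)=\frac{\eta^2/2+\Omega}{\eta+\eta^2/2-\Omega}.
\end{equation}
Here $g$ is strictly increasing in $\Omega$. In \eqref{Om}--\eqref{g} the parameter $r$ appears only in $F$. From \eqref{R}--\eqref{D} we obtain the implications
\begin{align}
D=0,\ \dot D\le0\quad&\Longrightarrow\quad \dot R\ge0\quad\Longrightarrow\quad W<0,\label{imp1}\\
D>0,\ \eta\ge b/\mu\quad&\Longrightarrow\quad \Big(\frac d{dt}+k\Big)(\Omega-\phi(\eta))>0.\label{imp2}
\end{align}

We need two facts about convergence. First, if $X$ or $u$ is eventually monotone, then it is constant on the $\omega$-limit set, and by \eqref{duff} the solution converges to an equilibrium.

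Second, off the axis and in the region $h+u<c$ we have
\begin{equation}\label{XX}
\frac d{dt}\big(e^{\lambda t}X\dot X\big)=e^{\lambda t}\big(\dot X^2+(c-h-u)X^2\big)>0.
\end{equation}
So a solution off the axis which converges to $O$ eventually satisfies $X\dot X<0$. In particular, $X$ has finitely many zeros. Since $\dot R=F+o(1)$ and $R$ reaches neither $0$ nor $-\infty$, such a solution satisfies
\begin{equation}\label{toO}
R\to-\gamma-\lambda,\qquad e^{\lambda t}h\to0,\qquad e^{\lambda t}W\to0.
\end{equation}
If $u>0$, it follows that $\eta\to0$ and that eventually $D>0$.

\step{Step 2: The three types of $\Gamma_r$}

Along $\Gamma_r$ we have $u(t)=\beta\int_{-\infty}^te^{b(\tau-t)}h(\tau)\,d\tau>0$, and $W$ is given by the corresponding integral of \eqref{W}. As $t\to-\infty$ we have $R\to\gamma$, and therefore
\begin{equation}\label{start}
\eta\to\eta_0(r):=\frac{b+2\gamma}\beta,\qquad D\to0,\qquad \Omega\to\phi(\eta_0).
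\end{equation}
Thus $F>0$ initially. As $\dot R<F$, we have $R<\gamma$ up to the first zero of $X$, and the formula for $u$ then gives $\eta<\eta_0$. Note that $\eta_0$ is strictly increasing in $r$.

Suppose that $\eta_0\le b/\mu$. By \eqref{W}, $e^{\lambda t}W$ is negative and decreasing as long as $X>0$. Hence $X$ never vanishes, and by \eqref{toO} $\Gamma_r$ does not converge to $O$.

Suppose that $\eta_0>b/\mu$, and let $(-\infty,t_*)$ be the maximal interval on which $X>0$ and $W>0$. There $\dot R<0$, so \eqref{D} and \eqref{start} give $D>0$. Then \eqref{imp2} and \eqref{start} give $\Omega>\phi_+(\eta)$. Three cases can occur.
\begin{itemize}
\item $t_*<\infty$ and $X(t_*)=0$. We call $\Gamma_r$ \emph{crossing}.
\item $t_*=\infty$. Since $R$ decreases, $X$ is eventually monotone. As $W(C^+)=-h_*^2/2<0$, the limit is $O$, and $\Gamma_r$ is a principal homoclinic orbit.
\item $t_*<\infty$, $X(t_*)>0$ and $W(t_*)=0$. By \eqref{imp2} we have $\eta(t_*)<b/\mu$, so $\dot W(t_*)<0$.
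\end{itemize}
In the last case, and also if $\eta_0\le b/\mu$, we call $\Gamma_r$ \emph{turning}. Equivalently, $W$ takes a negative value before $X$ has vanished. This is an open condition on $r$.

If $R\le-\gamma-\lambda$ at some time before $t_*$, then $R$ reaches $-\infty$ in finite time. Meanwhile $F\le0$, and so $W>0$ by \eqref{R}. Hence $F>0$ on $(-\infty,t_*)$ unless $\Gamma_r$ is crossing.

\step{Step 3: Comparison}

Fix $\bar r>1$ such that $\Gamma_{\bar r}$ is not crossing, and put $\eta_+=\eta_0(\bar r)$. If $\eta_+>b/\mu$, then on $(-\infty,t_*)$ the variable $\eta$ decreases along $\Gamma_{\bar r}$ from $\eta_+$ to some $\eta_-\in[0,b/\mu)$. We write the values of $\Omega,R,D,F$ on this arc as functions $\bar\Omega,\bar R,\bar D,\bar F$ of $\eta\in(\eta_-,\eta_+)$. By Step 2,
\begin{equation}\label{bar}
\bar D>0,\qquad \phi_+(\eta)<\bar\Omega<\eta+\eta^2/2.
\end{equation}
If $\eta_+\le b/\mu$, put $\eta_-=\eta_+$. In both cases we set $\bar\Omega=0$ on $(0,\eta_-]$, which makes $\bar\Omega$ continuous on $(0,\eta_+)$.

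\begin{lemma}\label{comp}
Let $1<r\le\bar r$. Consider a bounded solution with $X\ne0$, $u>0$ and $D>0$ on an interval $(t_1,t_2)$, which may be infinite. Assume that $(\eta,D,\Omega)\to(\eta_1,0,\Omega_1)$ as $t\downarrow t_1$, where $0<\eta_1<\eta_+$ and $\Omega_1\le\phi_+(\eta_1)$. Put
$$\Delta=\bar\Omega(\eta)-\Omega,\qquad \Theta=R-\bar R(\eta),\qquad K=e^{\lambda t}u^2\Delta.$$
Then $\Theta>0$ as long as $\eta>\eta_-$. On $(t_1,t_2)$ the function $K$ is nondecreasing and
\begin{equation}\label{K}
0<K<e^{\lambda t}hF.
\end{equation}
In particular, as $t\uparrow t_2$ the solution neither reaches $X=0$ nor converges to $O$.
\end{lemma}

\begin{proof}
Suppose that $\eta_1>\eta_-$. We have $\Theta=(\bar D-D)/2$, so $\Delta$ and $\Theta$ are initially positive by \eqref{bar}. Equations \eqref{Om} and \eqref{D} give $d\bar\Omega/d\eta=k(\bar\Omega-\phi)/(\eta\bar D)$. Thus, while $\eta>\eta_-$,
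\begin{equation}\label{Delta}
\frac{\dot K}{e^{\lambda t}u^2}=\dot\Delta+k\Delta=\frac{2k(\bar\Omega-\phi)}{\bar D}\,\Theta.
\end{equation}
So $K$ increases as long as $\Theta>0$. At a first zero of $\Theta$ we would have $\Omega<\bar\Omega$, $D=\bar D$ and $0<F\le\bar F$. By \eqref{g} this gives
$$\dot\Theta=\bar F\,g(\eta,\bar\Omega)-F\,g(\eta,\Omega)>0,$$
because $g(\eta,\bar\Omega)>\max(0,g(\eta,\Omega))$. This is impossible.

Where $\eta<\eta_-$ we have $K=-e^{\lambda t}W$, which is strictly increasing by \eqref{W}. This also covers the case $\eta_1\le\eta_-$, in which $\Omega_1\le0$. Hence $K$ is positive and nondecreasing. The upper bound in \eqref{K} follows from $\bar\Omega<\eta+\eta^2/2$ and \eqref{R}. Finally, $hF=-\dot X^2/2\le0$ at a zero of $X$, and $e^{\lambda t}hF\to0$ if the solution converges to $O$.
\end{proof}

\step{Step 4: Solutions with no further zero}

Define
$$E=\{X\ne0,\ u>0,\ D\le0,\ \Omega\le\phi_+(\eta)\}.$$

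\begin{lemma}\label{trap}
Let $1<r\le\bar r$, and let a solution lie in $E$ at time $t_0$. Then $X$ has no zero after $t_0$, and the solution does not converge to $O$. Lemma \ref{comp} applies on each maximal interval in $(t_0,\infty)$ on which $D>0$.
\end{lemma}

\begin{proof}
Let $t\ge t_0$ precede any zero of $X$ in $(t_0,\infty)$, and let $D(t)\le0$. We claim that the solution lies in $E$ at time $t$. Let $[\tau,t]\subset[t_0,t]$ be the largest interval with $D\le0$. Either $\tau=t_0$, or \eqref{imp1} applies at $\tau$. In both cases $\Omega\le\phi_+(\eta)$ at $\tau$. On $[\tau,t]$ the function $\phi_+(\eta)$ is nondecreasing, while $\dot\Omega<0$ wherever $\Omega>\phi_+(\eta)$. This proves the claim.

In $E$ we have $\Omega\le\eta/2$. Hence $F>0$, $R<\gamma$ and $\eta\le(b+2R)/\beta<\eta_+$. So every maximal interval with $D>0$ which begins before a zero of $X$ satisfies the assumptions of Lemma \ref{comp}. A first zero of $X$, or convergence to $O$, would occur at the end of such an interval, and is therefore excluded.
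\end{proof}

\step{Step 5: The threshold}

Let $1<r<\bar r$. We claim that $\Gamma_r$ stays in $X>0$ and does not converge to $O$, so that it is turning. By Step 2 we may assume $\eta_0(r)>b/\mu$. Let $(-\infty,t_2)$ be the maximal interval on which $X>0$ and $D>0$. Since $\eta_0(r)<\eta_+$, Lemma \ref{comp} applies by \eqref{start}. If $t_2=\infty$, the claim follows. Otherwise $D(t_2)=0$, the solution lies in $E$ at $t_2$ by \eqref{imp1}, and the claim follows from Lemma \ref{trap}.

Condition \eqref{hyp} implies $3\sigma>2b+1$. By \cite{leonov,chen}, $\Gamma_r$ therefore converges to $O$ for some $r>1$, and by the claim all larger parameters are crossing. Let $r_h<\infty$ be the infimum of the crossing parameters. We have $r_h>1$, because $\eta_0\to b/\beta<b/\mu$ as $r\downarrow1$. By the claim, $\Gamma_r$ is crossing for every $r>r_h$, and it behaves as stated in (i) for $r<r_h$.

By continuous dependence, $X\ge0$ on $\Gamma_{r_h}$, so $\Gamma_{r_h}$ is not crossing. It is not turning either, since that condition is open. This proves (i). From now on we take $\bar r=r_h$, so that $\eta_-=0$.

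\step{Step 6: Finitely many zeros}

Let $1<r\le r_h$, and suppose that $X$ has infinitely many zeros along a solution off the axis. This solution does not converge to an equilibrium. If $u\le0$ for all $t$, then $u\to0$ and the solution converges to $O$. So we may assume $u>0$. By Lemma \ref{trap} the solution never meets $E$.

We show that $\Omega>\phi_+(\eta)$ between consecutive zeros of $X$. Suppose that this fails at a time $t$; then $D(t)>0$. Let $(t_1,t_2)$ be the maximal interval around $t$ with $X\ne0$ and $D>0$. Just after a zero of $X$ we have $D<0$. Hence $D(t_1)=0$, and so $\Omega>\phi_+(\eta)$ at $t_1$. By \eqref{imp1}, $t_2$ is a zero of $X$. By \eqref{imp2}, the inequality $\Omega>\phi(\eta)$ persists while $\eta\ge b/\mu$. Therefore $\eta(t)<b/\mu$ and $W(t)\le0$. Now \eqref{W} gives $W(t_2)<0$, a contradiction.

Thus $\Omega$ is eventually positive and, by \eqref{Om}, decreasing. Let $\Omega_\infty$ be its limit. On the $\omega$-limit set we have $u\ge0$ and $W=\Omega_\infty u^2$. Consider a complete orbit in this set which is off the axis. It has $u>0$ and $\Omega\equiv\Omega_\infty$, so $\phi(\eta)\equiv\Omega_\infty$. Hence $\eta$ and $\dot u/u=\beta\eta-b$ are constant. As the orbit is bounded, $u$ and $h$ are constant, and the orbit is $C^+$ or $C^-$. The only bounded complete orbit on the axis is $O$. The $\omega$-limit set is connected, so the solution converges to an equilibrium. This contradiction proves (ii).
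\end{proof}

\section{Sharpness}
\label{sharp}

The bifurcation at $r_h$ is of the type analyzed in \cite{abs,ky}, provided that the separatrix value, the constant $A$ below, is positive. We verify this in Lemma \ref{sep} and draw the consequences in Theorem \ref{th:sharp}.

By \ref{app:lin}, for $r$ near $r_h$ there are $C^1$ coordinates $(a,s,n)$ near $O$ in which
\begin{equation}\label{lin}
\dot a=\gamma a,\qquad \dot s=-(\gamma+\lambda)s,\qquad \dot n=-bn,
\end{equation}
and in which the symmetry is $(a,s,n)\mapsto(-a,-s,n)$. Their linear parts are
$$\frac{\dot X+(\gamma+\lambda)X}{2\gamma+\lambda},\qquad \frac{\gamma X-\dot X}{2\gamma+\lambda},\qquad u.$$
As $a$ and $s$ vanish on the axis, they differ from their linear parts by $o(|X|+|\dot X|)$ near $O$. We fix a small box $B=\{|a|,|s|,|n|\le\delta\}$ in which $h+u<c$, and in which $R=-\lambda/2$ implies $as\ge h/4$.

Along $\Gamma_{r_h}$ the function $e^{bt}u$ is positive and increasing, so $\Gamma_{r_h}$ approaches $O$ with $a=0$ and $n>0$. By \eqref{toO} we can choose a point $(0,s_0,n_0)$ on it, with $|s_0|<\delta$ and $0<n_0<\delta$, near which
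\begin{equation}\label{near}
X>0,\qquad R<-\lambda/2,\qquad \dot u<0.
\end{equation}
For small $a>0$, $|s|\le\delta$ and $r$ near $r_h$, the solution through $(a,s,n_0)$ follows $\Gamma_r$ and returns to a point $(a',s',n_0)$ near $(0,s_0,n_0)$. If $a'=0$, it converges to $O$. Otherwise it leaves $B$ again, with $X$ having the sign of $a'$. By \eqref{XX}, $X$ vanishes during this second passage if and only if $a'<0$. The same applies to $\Gamma_r$ itself, whose value of $a'$ we denote by $-m(r)$.

\begin{lemma}\label{sep}
Let $\nu=b/\gamma$. There is $A>0$ such that, uniformly in $|s|\le\delta$,
\begin{equation}\label{ret}
a'=-m(r)+(A+o(1))\,a^\nu,\qquad s'=s_0+o(1)
\end{equation}
as $a\downarrow0$ and $r\to r_h$. Moreover $m(r_h)=0$, and $m(r)>0$ for $r>r_h$.
\end{lemma}

\begin{proof}
If $m(r)=0$, then $\Gamma_r$ is a principal homoclinic orbit. If $m(r)<0$, then $X$ has a positive local minimum before any zero. There $W<0$ by \eqref{R}, so $\Gamma_r$ is turning. As $\Gamma_r$ is crossing for $r>r_h$, we have $m(r)>0$ for these $r$.

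By \eqref{lin}, the solution through $(a,s,n_0)$ leaves $B$ at
$$\big(\delta,\ s(a/\delta)^{(\gamma+\lambda)/\gamma},\ n_0(a/\delta)^\nu\big).$$
The second coordinate is of smaller order than the third, and the passage from there to $(a',s')$ is a $C^1$ map. This gives \eqref{ret} with some $A\in\mathbb R$.

To find the sign of $A$, let $r=r_h$. Consider the solutions through $(X,\dot X,u)=(\epsilon,0,u_0)$, where $u_0>0$ is small and fixed and $\epsilon\downarrow0$. They start in $E$. Let them leave $B$ at time $0$ with third coordinate $n_\epsilon$. Then $n_\epsilon>0$ tends to zero and the second coordinate is $o(n_\epsilon)$. So it suffices to show that $a'\ge\kappa n_\epsilon$. Here and below $\kappa$ denotes various positive constants independent of $\epsilon$.

The return time $t'$ is bounded, and on $[0,t']$ the solution is close to $\Gamma_{r_h}$, so $D>0$ there. By Lemmas \ref{trap} and \ref{comp} we have $\Delta,\Theta>0$. Since $u=F/(1+\eta/2-\Omega/\eta)$, the functions $(\eta,\Delta,\Theta)$ are smooth coordinates near any compact arc of $\Gamma_{r_h}$, and the arc is given by $\Delta=\Theta=0$. On a fixed short interval $[0,\tau]$ the distance of the solution from $\Gamma_{r_h}$ is at least $\kappa n_\epsilon$. Hence $\Delta+\Theta\ge\kappa n_\epsilon$ there. Now \eqref{Delta} gives $\dot\Delta\ge\kappa n_\epsilon-\kappa^{-1}\Delta$ on $[0,\tau]$, and so $K(\tau)\ge\kappa n_\epsilon$.

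By Lemma \ref{trap} we have $a'>0$. Thus, during the second passage through $B$, there is a first time $t''$ at which $R=-\lambda/2$. On $[t',t'']$ we have $D>\lambda-b>0$, so $K$ is nondecreasing up to $t''$. By \eqref{lin}, the function $e^{\lambda t}as$ is constant during the passage. Evaluating \eqref{K} at $t''$ yields
$$\kappa n_\epsilon\le K(t'')\le\Big(c+\frac{\lambda^2}4\Big)e^{\lambda t''}h(t'')\le(4c+\lambda^2)\,e^{\lambda t'}a's'.$$
As $t'$ and $s'$ are bounded, this shows $A>0$.
\end{proof}

\begin{theorem}\label{th:sharp}
Assume \eqref{hyp}. For all $r>r_h$ sufficiently close to $r_h$ there is a periodic orbit on which $X$ changes sign. If $\gamma>b$ at $r=r_h$, then the entropy is also positive for these $r$.
\end{theorem}

\begin{proof}
Write $m=m(r)$. By \eqref{ret}, the map $(a,s)\mapsto(\max(0,-a'),-s')$ extends to a continuous map of $[0,m]\times[-\delta,\delta]$ into itself, which sends the side $a=0$ into the side $a=m$. By Brouwer's theorem it has a fixed point, and there $a>0$ and $(a',s')=(-a,-s)$. By symmetry this gives the periodic orbit.

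Let $\nu<1$ and $\Pi=[-m/2,m/2]\times[-\delta,\delta]$. By \eqref{ret} we have $a'>m/2$ on $a=m/2$, and $a'<-m/2$ on $a=a_1$ for some small $a_1>0$. Also $|s'|<\delta$. Consider a path in $\Pi$ joining the sides $a=\pm m/2$. In each of the two disjoint strips $a_1\le\pm a\le m/2$ it has a subpath whose image is again such a path. Hence every sequence of strips is followed by an orbit, and the return map has a compact positively invariant set which factors onto the full shift on two symbols. The return time is bounded on the strips, so the entropy is positive.
\end{proof}

\section{Convergence}
\label{conv}

Now let $\sigma=10$ and $b=8/3$, so that \eqref{hyp} holds, $\lambda=11$ and $\beta=52/3$. Hassard and Zhang \cite{hz} proved that there is a principal homoclinic orbit for some $r$ between $13.9265$ and $13.927$. By Theorem \ref{th:conf} this parameter is $r_h$.

\begin{theorem}\label{main}
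Let $\sigma=10$ and $b=8/3$.
\begin{enumerate}
\item[(i)] If $0<r\le r_h$, then the $\omega$-limit set of every solution is an equilibrium or a periodic orbit. On every periodic orbit, $X$ has no zero and exactly one maximum and one minimum per period.
\item[(ii)] The entropy is zero for $0<r\le r_h$, and it is positive for all $r>r_h$ sufficiently close to $r_h$.
\item[(iii)] If $1<r<r_h$, then all solutions converge to equilibria if and only if $\Gamma_r$ converges to $C^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
At $r=r_h$ we have $\gamma>7>b$, so Theorem \ref{th:sharp} gives the second half of (ii). For $r<(\sigma+b)(b+1)/\sigma$, and in particular for $r\le3$, every solution converges to an equilibrium \cite{lkkk,kmkk}. We may therefore assume $3\le r\le r_h$. Then
$$20\le c\le130,\qquad \gamma<7.2,\qquad 8/3\le h_*=2c/15\le52/3.$$

In Step 1 we define a cross-section at the minima of $X$ and a plane which is transported by the linearized flow. In Steps 2 to 4 we follow this plane from one minimum to the next. Step 5 shows that the return map preserves an order, and Step 6 determines the limit sets.

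\step{Step 1: The cross-section and the transported plane}

In the half-space $X>0$ we use the coordinates $(h,R,u)$. Let
$$V=\{R=0,\ \dot u<0,\ \dot R>0\}=\{(h,u):\ h>0,\ \beta h<bu,\ h+u<c\}.$$
The points of $\overline V$ with $h>0$ have $D\le0$ and $W<0$, so they lie in $E$.

Suppose that a solution has $R<0$ and $\dot u<0$ at some time, and that it later reaches $R=0$ within $X>0$. We claim that the first such point lies in $V$. Indeed,
\begin{equation}\label{udot}
\frac d{dt}\big(e^{bt}\dot u\big)=2\beta e^{bt}hR
\end{equation}
shows that $\dot u<0$ there. If $\dot R=0$ there, then $\ddot R=-\dot u>0$, contradicting $R<0$ just before. By \eqref{udot}, this situation arises whenever $u$ is not eventually monotone. Hence:
\begin{equation}\label{meet}
\text{a solution staying in $X>0$ converges to $O$ or $C^+$, or it meets $V$.}
\end{equation}

Write a variation of $(h,R,u)$ as $(2h\xi,\rho,\zeta)$. The first variation equation is
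\begin{equation}\label{var}
\dot\xi=\rho,\qquad \dot\rho=-(2R+\lambda)\rho-2h\xi-\zeta,\qquad \dot\zeta=2\beta h\xi-b\zeta,
\end{equation}
and the direction of the flow is its solution $(R,\dot R,\dot u)$. The plane $\rho=P\xi-Q\zeta$ is transported by \eqref{var} if
\begin{align}
\dot P&=-P(P+2R+\lambda)+2h(\beta Q-1),\label{P}\\
\dot Q&=1-Q(P+2R+\lambda-b).\label{Q}
\end{align}

Fix a solution which starts in $V$ at time $0$, and a vector $(\xi_0,0,\zeta_0)$ with $\xi_0,\zeta_0>0$. Together with the direction of the flow, this vector spans the plane with
$$Q(0)=-\dot R(0)/\dot u(0)>0,\qquad P(0)=Q(0)\zeta_0/\xi_0>0.$$
As long as the solution of \eqref{P} and \eqref{Q} exists, we have $Q>0$ and
\begin{equation}\label{rel}
\dot R=PR-Q\dot u.
\end{equation}
By Lemma \ref{trap}, $R$ is finite at all times $t\ge0$. While $P\ge-\lambda$, equation \eqref{Q} bounds $Q$ on bounded time intervals, and \eqref{P} then bounds $P$. So $(P,Q)$ cannot blow up while $P\ge-\lambda$.

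\begin{lemma}\label{osc}
The equilibrium $C^+$ is asymptotically stable. If $P\ge-\lambda$ for all $t\ge0$, then $R$ has arbitrarily large zeros.
\end{lemma}

\begin{proof}
The characteristic polynomial at $C^+$ is
$$z(z+\lambda)(z+b)+2h_*(z+2\sigma).$$
It is stable, because $(\lambda+b)(\lambda b+2h_*)>4\sigma h_*$ for $h_*\le52/3$. For real $z\ge-\lambda$ the first term is at least $-\lambda b^2/4>-20$, and the second is at least $48$. So there is a real root $z_0<-\lambda$. The other two roots have a sum larger than $-b$, and hence are not real.

If $R$ has no large zeros, then $X$ is eventually monotone, and by Lemma \ref{trap} the solution converges to $C^+$. It is asymptotic to a nonzero solution of the linearized equation, belonging either to the non-real roots or to $z_0$, see \cite[Chapter 13]{cl}. The eigenvectors of \eqref{var} are $(1,z,2\beta h_*/(z+b))$. In the first case $R$ would oscillate. In the second case $\dot R/R\to z_0<-\lambda$, and eventually $\dot u/R<0$. But then \eqref{rel} gives $\dot R/R>P\ge-\lambda$, a contradiction.
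\end{proof}

\step{Step 2: From the minimum to the maximum}

Let $(0,t_2)$ be the maximal interval on which $R>0$. There $R<\gamma<7.2$. Since $\eta(0)<b/\beta$, equation \eqref{D} gives $\eta<(b+14.4)/\beta<1$, that is, $u>h$. Moreover
$$F\le7.2^2-R^2+\lambda(7.2-R)\le\tfrac{23}9\,(7.2^2-R^2).$$
Hence $G=R^2+\frac9{16}h$ satisfies
$$\dot G=2R\left(F-\tfrac7{16}h-u\right)\le\tfrac{46}9R\,(7.2^2-G).$$
As $h(0)<h_*$, we obtain $G<7.2^2$, and so
\begin{equation}\label{93}
h<93\qquad\text{up to the time }t_2.
\end{equation}

By \eqref{P} and \eqref{Q}, the function $S=P+2hQ$ satisfies
$$\dot S=-S(P+2R+\lambda)+4hQ(\sigma+R).$$
So $S>0$ up to $t_2$. If $P=-\lambda$ at some time up to $t_2$, then $2hQ>\lambda$, and
$$\dot P=2\lambda R+2\beta hQ-2h>\beta\lambda-186>0.$$
Thus $P>-\lambda$ up to $t_2$, and $t_2<\infty$ by Lemma \ref{osc}. At $t_2$ we have $-Q\dot u=\dot R\le0$. The solution is not an equilibrium, so $\dot R(t_2)<0<\dot u(t_2)$.

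\step{Step 3: $u\ge u_*$ at the maximum}

Let $\Psi=\frac{2\sigma}\beta(u_*-u)-R^2-2\sigma R$. Then $\dot R=\Psi+9R-\dot u/\beta$, and differentiation gives
\begin{equation}\label{Psi}
\frac d{dt}\big(e^{2\sigma t}h\Psi\big)=-e^{2\sigma t}\,\dot h\,\Big(9R+90-\frac{\dot u}\beta\Big).
\end{equation}
On $[0,t_2]$ we have $\dot u/\beta=h-\frac2{13}u<\frac{11}{13}\cdot93<90$, so the right-hand side is nonpositive.

Suppose that $u(t_2)<u_*$. Then $\Psi(t_2)>0$, and so $\Psi>0$ on $[0,t_2]$. Also $h(t_2)>c-u(t_2)>h_*$. By \eqref{udot}, $\dot u$ has exactly one zero $t_1\in(0,t_2)$. Put $h_1=h(t_1)$ and $d=h_*-h_1$. On $[t_1,t_2]$ we have $\beta h_1/b\le u<u_*$. Therefore $d>0$, and on this interval
$$\Psi\le\frac{2\sigma d}b,\qquad R<\frac db,\qquad \frac{\dot u}\beta\le h-h_1.$$
Since $\sigma b/d>1$, the bound on $R$ and Bernoulli's inequality give
$$e^{2\sigma(t-t_1)}\ge\Big(\frac h{h_1}\Big)^{\sigma b/d}\ge1+\frac{\sigma b}d\cdot\frac{h-h_1}{h_1}.$$
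We integrate \eqref{Psi} from $t_1$ to the time at which $h=h_*$ and obtain
$$\frac{2\sigma d}b\,h_1\ge h_1\Psi(t_1)\ge d\,(90-d)\Big(1+\frac{\sigma b}{2h_1}\Big).$$
As $h_1\le52/3-d$, this implies $130-\frac{15}2d\ge\frac{23}{13}(90-d)$, which is false for $d>0$. Hence $u(t_2)\ge u_*$.

\step{Step 4: From the maximum to the next minimum}

Let $(t_2,t_3)$ be the maximal interval on which $R<0$. The bound $h<93$ remains true there. The function
$$N=\beta\dot R+\dot u=2\sigma(u_*-u)-\beta R(R+\lambda)$$
satisfies $N(t_2)\le0$ by Step 3. Differentiation and \eqref{rel} give
\begin{equation}\label{N}
\dot N=-(2R+\lambda)N-(9-2R)\dot u,\qquad (\beta Q-1)\dot u=\beta PR-N.
\end{equation}
In particular $\beta Q(t_2)\ge1$.

Suppose first that $P(t_2)<0$. Consider the maximal interval after $t_2$ on which $R<0$, $\dot u>0$ and $-\lambda<P<0$. It is bounded by Lemma \ref{osc}. At its right endpoint, the first equation in \eqref{N} gives $N<0$, and the second then gives $\dot u>0$ and $\beta Q>1$. Also $R<0$ there, since $\beta\dot R=N-\dot u<0$ on the interval. If $P=-\lambda$ at the endpoint, then \eqref{N} and $\dot u\le\beta h$ give
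$$\dot P=2\lambda R+2h(\beta Q-1)>2\lambda R+2PR=0,$$
which is impossible. So $P=0$ at the endpoint.

Whatever the sign of $P(t_2)$, there is thus a time in $[t_2,t_3)$, up to which $P>-\lambda$, at which
\begin{equation}\label{cone}
P\ge0,\qquad M:=Q(2P+\beta)\ge1.
\end{equation}
We show that \eqref{cone} persists while $R\le0$. Equation \eqref{P} can be written as
$$\dot P=-P(P+2R+\lambda+4hQ)+2h(M-1),$$
so $P\ge0$ as long as $M\ge1$. If $M=1$ and $P\ge0$, then $\theta=\beta Q$ lies in $(0,1]$ and $2PQ=1-\theta$. By \eqref{P} and \eqref{Q},
\begin{align*}
\dot M&=\beta+b-\lambda-(1-\theta)\Big(\lambda-\frac\beta2\Big)-2R(2-\theta)-\frac{4h}\beta\,\theta(1-\theta)\\
&\ge9-\frac73-\frac{93}\beta>0.
\end{align*}
Hence \eqref{cone} holds up to $t_3$, and $t_3<\infty$ by Lemma \ref{osc}. At $t_3$ we have $-Q\dot u=\dot R\ge0$. Therefore $\dot u<0<\dot R$, and the solution has returned to $V$.

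\step{Step 5: The return map}

By Steps 2 to 4, the first return map $T\colon V\to V$ is defined on all of $V$, and $X$ has exactly one maximum between consecutive returns. The flow crosses $V$ transversally and always in the same direction. So $T$ is smooth and injective, and $\det DT>0$.

Let $(\xi,\rho,\zeta)$ solve \eqref{var} with initial value $(\xi_0,0,\zeta_0)$. It is linearly independent of $(R,\dot R,\dot u)$, and on $[0,t_3]$ both vectors lie in a plane which is a graph over the coordinates $(\xi,\zeta)$. Hence $R\zeta-\dot u\xi$ does not vanish on $[0,t_3]$. It is positive at $0$, and therefore $\xi(t_3)>0$.

The image of $(\xi_0,0,\zeta_0)$ under $DT$ is obtained from $(\xi,\rho,\zeta)(t_3)$ by subtracting a multiple of $(0,\dot R,\dot u)(t_3)$. It has the form $(\xi(t_3),0,\zeta_1)$ and lies in the transported plane. So $\zeta_1=P(t_3)\xi(t_3)/Q(t_3)\ge0$ by \eqref{cone}. Since $\xi_0,\zeta_0>0$ were arbitrary, all entries of $DT$ in the coordinates $(h,u)$ are nonnegative.

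The triangle $V$ is convex and contains the componentwise minimum of any two of its points. We can thus apply the following variant of a theorem of de Mottoni and Schiaffino \cite{ms}, see also \cite{smith}. A proof is given in \ref{app:planar}. Inequalities between points are understood componentwise.

\begin{lemma}\label{planar}
Let $V\subset\mathbb R^2$ be open, convex and closed under componentwise minima. Let $T\in C^1(V,V)$ be injective, and let $DT$ have nonnegative entries and positive determinant. Then $p\le q$ implies $T(p)\le T(q)$, and both coordinates of every orbit of $T$ are eventually monotone.
\end{lemma}

\step{Step 6: Limit sets}

Consider a solution which does not converge to an equilibrium, and let $L$ be its $\omega$-limit set. By Theorem \ref{th:conf} and symmetry we may assume that $X>0$ for all $t\ge0$. By \eqref{meet} the solution meets $V$ at a point $p$, and by Lemma \ref{planar} the sequence $T^j(p)$ converges to some $p_\infty\in\overline V\cap L$.

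By transversality, every point of $L\cap V$ is an accumulation point of this sequence. So if $L\cap V\neq\emptyset$, then $p_\infty\in V$ is a fixed point of $T$, and $L$ is the periodic orbit through $p_\infty$. This orbit has the form stated in (i).

Suppose that $L\cap V=\emptyset$. We have $C^+\notin L$, since $C^+$ is asymptotically stable. By \eqref{meet}, every orbit in $L$ which stays in $X>0$ converges to $O$. By Lemma \ref{trap}, $L$ is therefore disjoint from $E$. So $p_\infty$ lies on the axis, and $O\in L$. The solution does not converge to the saddle $O$, and it stays in $X>0$. Hence $\Gamma_r\subset L$. For $r<r_h$ this contradicts Theorem \ref{th:conf}(i).

For $r=r_h$ we use Lemma \ref{sep}. As $\nu<1$, there is a small $a_0>0$ such that $a'>2a$ for $0<a\le a_0$. Since $\Gamma_{r_h}\subset L$, the solution passes through points $(a,s,n_0)$ with $0<a\le a_0$ at arbitrarily large times. Each such passage leads to one with $a\le a_0<a'$. So $L$ contains a point near $(0,s_0,n_0)$ with $a\ge a_0$. This point satisfies \eqref{near}, and its orbit reaches $R=0$ within $X>0$. By Step 1 it meets $V$, a contradiction. This proves (i).

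By (i), every recurrent point is an equilibrium or lies on a periodic orbit. So every ergodic invariant probability measure has zero entropy, and the variational principle completes the proof of (ii).

Finally, let $r<r_h$. If all solutions converge to equilibria, then $\Gamma_r$ converges to $C^+$ by Theorem \ref{th:conf}(i). Conversely, let $\Gamma_r$ converge to $C^+$, and suppose that $q=(q_1,q_2)\in V$ is a fixed point of $T$. For small $\epsilon>0$, the solution through $p=(\epsilon,q_2)\in V$ follows the axis towards $O$, and then follows $\Gamma_r$ into the basin of $C^+$. Hence $T^j(p)\to(h_*,u_*)$. But $p\le q$ implies $T^j(p)\le q$, and $q_1<h_*$. So $T$ has no fixed point, and (iii) follows from (i).
\end{proof}

\section{Conclusions}
\label{con}

We have shown that for $\sigma=10$ and $b=8/3$ chaos in the Lorenz equations begins exactly at the principal homoclinic bifurcation:
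$$\inf\{r>0:\ \text{the entropy of \eqref{lorenz} is positive}\}=r_h\in(13.9265,\,13.927).$$
Up to and including $r_h$, every limit set is an equilibrium or a periodic orbit. For all $\sigma>\max(1,2b-1)$, the same bifurcation creates the first solutions along which $X$ changes sign infinitely often.

It remains open whether all solutions converge to equilibria for $12<r\le r_h$. By Theorem \ref{main}, the only possible obstruction is a periodic orbit in one half-space with a single maximum of $X$. For a given $r<r_h$, it is enough to verify that the one trajectory $\Gamma_r$ reaches the basin of $C^+$; no global Lyapunov function is needed.

\appendix

\section{Linearization}
\label{app:lin}

We use Belitskii's theorem \cite{belitskii} for vector fields with a parameter, see \cite[Section 3.1]{hs}.

\begin{lemma}
Let a smooth family of vector fields $f_r$ have a hyperbolic equilibrium at $0$. Suppose that the eigenvalues of $Df_{r_0}(0)$ are real and simple, and that none of them is the sum of a negative and a positive one. Then for $r$ near $r_0$ there is a local $C^1$ diffeomorphism $H_r$ with $H_r(0)=0$ and $DH_r(0)=I$ which conjugates the flow to its linearization. It depends continuously on $r$ in the $C^1$ topology.
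\end{lemma}

At $O$ the two sums are $\gamma-b$ and $-\lambda$. Neither is an eigenvalue, since $0<b<\lambda$. If $J$ is the linear symmetry of \eqref{lorenz}, then $\frac12(H_r+J\circ H_r\circ J)$ has the same properties as $H_r$ and commutes with $J$. Passing to a basis of eigenvectors gives \eqref{lin}.

\section{Proof of Lemma \ref{planar}}
\label{app:planar}

Integrating $DT$ along the segment from $p$ to $q$ shows that $p\le q$ implies $T(p)\le T(q)$.

Now let $p_1>q_1$ and $p_2<q_2$, and put $w=(q_1,p_2)\in V$. Consider the images of the segments $[w,p]$ and $[w,q]$. Along these two curves both coordinates $x_1,x_2$ are nondecreasing, and each curve can be parametrized by $\ell=x_1+x_2$. Since $\det DT(w)>0$, near $T(w)$ the first curve has the larger $x_1$ at equal $\ell$. The curves meet only at $T(w)$, so this remains true up to the largest common value of $\ell$. If this value belongs to $T(q)$, then $T_1(p)>T_1(q)$. If it belongs to $T(p)$, then $T_2(p)<T_2(q)$. Thus $T(p)-T(q)$ does not lie in the open quadrant opposite to that of $p-q$.

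Consider the differences $T^{j+1}(p)-T^j(p)$ along an orbit. If one of them lies in the closed first or the closed third quadrant, then all later ones lie in that quadrant. Otherwise they all lie in the open second quadrant, or all in the open fourth quadrant. In each case both coordinates are eventually monotone.

\end{document}
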